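\documentclass[10pt]{article}
\usepackage{amssymb,amsfonts,amsmath,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\bA}{{\mathbb A}}
\newcommand{\bC}{{\mathbb C}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\calF}{{\mathcal F}}
\newcommand{\calG}{{\mathcal G}}
\newcommand{\calH}{{\mathcal H}}
\newcommand{\calL}{{\mathcal L}}
\newcommand{\calM}{{\mathcal M}}
\newcommand{\calO}{{\mathcal O}}
\newcommand{\calR}{{\mathcal R}}
\newcommand{\calU}{{\mathcal U}}
\newcommand{\calV}{{\mathcal V}}
\newcommand{\calW}{{\mathcal W}}
\newcommand{\calX}{{\mathcal X}}
\newcommand{\calY}{{\mathcal Y}}
\newcommand{\rH}{{\mathrm H}}
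\newcommand{\rL}{{\mathrm L}}
\newcommand{\rR}{{\mathrm R}}
\newcommand{\DB}{{\underline{\Omega}^0}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\ob}{ob}
\DeclareMathOperator{\Res}{Res}

\begin{document}
\title{On the deformation spaces of Gorenstein Du Bois singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $(X,x)$ be an isolated Gorenstein Du Bois singularity over $\bC$, for instance a Gorenstein log canonical one, and let $S$ be the base of its miniversal deformation. We prove that if $S$ is normal, then it underlies a generalized log canonical pair, and that it is of klt type if $(X,x)$ is moreover rational. Without any assumption on $S$, the same holds for all its normal retracts and normal finite images. We prove parallel statements for the Kuranishi spaces of singular Calabi--Yau varieties, and for Hilbert schemes at arithmetically Gorenstein subschemes with Du Bois cone.

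As an application, Vakil's Murphy's law fails for each of these deformation problems, even up to retraction.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Overview}
Vakil \cite{Vak} showed that many deformation problems satisfy Murphy's law: up to a smooth factor, every singularity of finite type over $\bZ$ occurs on their deformation spaces. One of his examples is the class of isolated normal Cohen--Macaulay threefold singularities. It is natural to ask whether the law survives for the Gorenstein singularities of the minimal model program, namely the canonical and log canonical ones. Their deformations can be obstructed, as one sees from Altmann's description of the toric case \cite{Alt}. Using that description, Petracci \cite[Theorem B]{Pet} proved that Murphy's law fails for isolated $\bQ$-Gorenstein \emph{toric} singularities.

The same question arises globally. Smooth Calabi--Yau varieties are unobstructed by the Bogomolov--Tian--Todorov theorem. Their deformation theory remains under control for several classes of complete intersection or isolated singularities; see \cite{Nam}, \cite{FL} and the recent papers \cite{Ten}, \cite{Ima}. However, Gross \cite{Gro} found obstructed Calabi--Yau varieties with canonical singularities. As far as we know, no singularity type had been excluded, either for Gorenstein canonical singularities or for Calabi--Yau varieties with such singularities.

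In this paper we answer both questions in the negative, for the larger class of Gorenstein Du Bois singularities. This class contains the Gorenstein log canonical and semi-log canonical singularities \cite[Chapter 6]{Kol}. We show that a normal deformation space is log canonical in a generalized sense, and is of klt type when the object being deformed has rational singularities.

\subsection{Main results}
Our conventions on germs are collected in Subsection \ref{notation}.

\subsubsection{Singularities of deformation spaces}
A normal deformation space need not be $\bQ$-Gorenstein, so we use the following notion.

\begin{dfn}\label{Dfn-glc}
We call a normal variety $M$ {\bf generalized log canonical} if there are a projective resolution $\mu:Y\to M$ and a $\bQ$-divisor $\Delta$ on $Y$, with simple normal crossing support and coefficients $\leq 1$, such that $\mu_*\Delta\geq 0$ and $-(K_Y+\Delta)$ is $\mu$-nef. If the coefficients can be taken $<1$, we call $M$ {\bf generalized klt}.
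\end{dfn}
In other words, $M$ underlies a generalized lc (resp.\ klt) pair in the sense of \cite{BZ}. A $\bQ$-Gorenstein generalized log canonical variety is log canonical. A generalized klt variety is locally of klt type, and so has rational singularities. See Lemma \ref{Lem-glc}.

\begin{thm}[Section \ref{Sec-proof}]\label{Intro-main}
Let $(S,s)$ be one of the following germs.
\begin{enumerate}
\item[\rm(I)] The base of the miniversal deformation of an isolated Gorenstein Du Bois singularity.
\item[\rm(II)] The Hilbert scheme of a projective space at a subscheme $X$ of positive dimension whose homogeneous coordinate ring is Gorenstein and Du Bois.
\item[\rm(III)] The Kuranishi space of a connected projective Gorenstein Du Bois scheme $X$ of dimension $d\geq 3$ with $\omega_X\cong\calO_X$ and $\rH^i(X,\calO_X)=0$ for $0<i<d$.
\end{enumerate}
Let $(M,o)$ be a normal germ satisfying one of the following conditions.
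\begin{enumerate}
\item[\rm(a)] There are morphisms of germs $S'\to S\to M$ whose composition is finite and surjective.
\item[\rm(b)] $M$ is the normalization of an irreducible component $S_1$ of $S$, where $S$ is reduced at the generic point of $S_1$ and the variety $S_1$ is smooth in codimension one.
\end{enumerate}
Then $(M,o)$ is generalized log canonical. It is generalized klt if the singularity in {\rm(I)}, the ring in {\rm(II)}, or the scheme $X$ in {\rm(III)} has rational singularities.
\end{thm}

Condition (a) holds if $M=S$, if $M$ is a retract of $S$, or if $M$ is the quotient of $S$ by a finite group. In the last two cases $S$ may be reducible or non-reduced. We do not assume that the object being deformed is smoothable, and in (II) and (III) its singularities need not be isolated. For example, (II) applies to the Stanley--Reisner schemes of triangulated spheres.

\subsubsection{Murphy's law}
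\begin{cor}[Subsection \ref{SSec-Murphy}]\label{Intro-Murphy}
No germ of type {\rm(I)}, {\rm(II)} or {\rm(III)} has a retract with the singularity type of $\{x^4+y^4+z^4=0\}\subset\bA^3$ at the origin. In particular, Murphy's law fails for each of the three classes. So does its weaker form, Murphy's law up to retraction \emph{\cite{Jel}}.
\end{cor}

\begin{rmk}
One cannot replace ``Gorenstein'' by ``Cohen--Macaulay'' in {\rm(I)}. Indeed, the threefold singularities of \cite{Vak} can be taken to be cones over smooth surfaces in sufficiently ample embeddings, and such cones are Du Bois. We also point out that Theorem \ref{Intro-main} makes no claim about the normalization of a component which satisfies neither {\rm(a)} nor {\rm(b)}.
\end{rmk}

\subsubsection{The method}
By Gorenstein duality and versality, the dual Kodaira--Spencer map onto $\Omega_S$ has a section after adding a free module to its source. We place the relevant local cohomology of the fibres inside the Hodge bundles of an auxiliary projective family. The Du Bois condition ensures that it remains a subbundle along the boundary. The section then gives a Higgs subbundle over an alteration of $M$, and its determinant gives the anti-nef divisor $K_Y+\Delta$.

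The negativity that we use is that of kernels of Higgs fields \cite{Sim}, \cite{Zuo}, \cite{Bru}. For smooth Calabi--Yau varieties, our use of it corresponds to the lower bound for the Ricci curvature of the Weil--Petersson metric \cite{Wan}. The idea of studying a local deformation inside a projective family appears in \cite{Loo}. There is also a related picture in characteristic $p$. Deformation spaces of ordinary smooth Calabi--Yau varieties carry Frobenius liftings \cite{AZ}, and normal varieties with a Frobenius lifting are $F$-split \cite{Zda}. We do not reduce modulo $p$, so we need no conjecture on ordinary reduction.

\subsection{Notations}\label{notation}
Schemes are quasi-projective over $\bC$, and varieties are integral. A germ is a pointed scheme up to \'etale neighbourhoods. It is generalized log canonical (resp.\ klt) if some representative is. By Artin approximation \cite{Art}, germs with isomorphic completions are isomorphic. Alterations are projective.

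An {\bf snc pair} $(T,D)$ is a smooth variety with a reduced simple normal crossing divisor. A morphism $(T',D')\to(T,D)$ is required to send $T'\setminus D'$ into $T\setminus D$.

We write $L$ for cotangent complexes, taken over $\bC$ if no base is shown, and $\fib$ for the cone shifted by $[-1]$. We write $\DB_X$ for the degree zero part of the Du Bois complex, so that $X$ is Du Bois if $\calO_X\simeq\DB_X$. For $Z\subset X$ closed, we put $\DB_{X,Z}=\fib(\DB_X\to\DB_Z)$.

\subsection{Organizations}
Section 2 contains the facts that we need on generalized pairs, Higgs bundles and semistable models. In Section 3, we turn versality into a splitting of the dual Kodaira--Spencer map. In Section 4, we embed local cohomology into Hodge bundles. In Section 5, we prove the main results.

\section{Preliminaries}

\subsection{Generalized log canonical singularities}
\begin{lem}\label{Lem-glc}
Let $M$ be a normal affine variety.
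\begin{enumerate}
\item If $M$ is generalized log canonical and $K_M$ is $\bQ$-Cartier, then $M$ is log canonical.
\item If $M$ is generalized klt, then $(M,\Delta_M)$ is klt for some $\Delta_M\geq0$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) The divisor $K_Y+\Delta-\mu^*K_M$ is anti-nef over $M$ and has effective pushforward. By the negativity lemma it is effective. Thus $K_Y-\mu^*K_M\geq-\Delta$.

(2) The divisor $-(K_Y+\Delta)$ is nef and big over $M$. By Kodaira's lemma and Bertini's theorem, it is $\bQ$-linearly equivalent to some $\Delta'\geq0$ such that $(Y,\Delta+\Delta')$ is sub-klt. Take $\Delta_M=\mu_*(\Delta+\Delta')$.
\end{proof}

\begin{lem}\label{Lem-descent}
Let $M$ be a normal variety, $(T,D)$ an snc pair and $\pi:T\to M$ an alteration. Let $\calL\subset\omega_T(D)$ be an invertible subsheaf such that
\begin{enumerate}
\item $\calL$ has degree $\leq0$ on every complete curve contracted by $\pi$;
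\item $\calL$ contains the image of $\pi^*\omega_M$ over a smooth open subset of $M$ whose complement has codimension $\geq2$.
\end{enumerate}
Then $M$ is generalized log canonical. If $\calL\subset\omega_T$, then $M$ is generalized klt.
\end{lem}
\begin{proof}
Let $\Gamma$ be the group of a Galois closure of $\bC(T)/\bC(M)$. For a projective resolution $Y\to M$, let $\rho:\hat Y\to Y$ be the normalization of $Y$ in this Galois closure. By flattening $\pi$, we can choose $Y$ such that $\hat Y$ maps to $T$. The same then holds for every higher resolution.

View the pullback of $\calL$ to $\hat Y$ as a sheaf of rational top forms. It equals $(\rho^*\omega_Y)(\hat\Delta)$ for a Cartier divisor $\hat\Delta$. Define $\Delta$ by
\[\rho^*\Delta=\frac1{|\Gamma|}\sum_{\gamma\in\Gamma}\gamma^*\hat\Delta.\]
By (1), $-(K_Y+\Delta)$ is nef over $M$. The formation of $K_Y+\Delta$ commutes with pullback to higher resolutions, so we may assume that $\Delta$ has simple normal crossing support.

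Let $F\subset Y$ be a prime divisor, and let $\hat F$ be any prime divisor above it, with ramification index $e$. A generator of $\rho^*\omega_Y$ vanishes to order $e-1$ along $\hat F$. A section of $\omega_T(D)$ has at most a simple pole along $\hat F$, and a section of $\omega_T$ has no pole. So the coefficient of $\hat F$ in $\hat\Delta$ is at most $e$, and at most $e-1$ if $\calL\subset\omega_T$. Hence the coefficient of $F$ in $\Delta$ is $\leq1$, resp.\ $<1$. If $F$ is not exceptional, this coefficient is $\geq0$ by (2).
\end{proof}

\subsection{Higgs bundles}
Let $(T,D)$ be an snc pair. Higgs fields are logarithmic, so they have the form $\theta:E\to\Omega^1_T(\log D)\otimes E$. A subbundle is a locally split subsheaf. A polarizable variation of Hodge structure on $T\setminus D$ with unipotent local monodromies has a canonical extension $(\calV,\nabla,F)$ to $T$. We call $(\gr_F\calV,\gr_F\nabla)$ a {\bf canonical Higgs bundle}.

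\begin{dfn}
By a {\bf Higgs bundle of Hodge type}, we mean one that has a finite filtration by Higgs subbundles whose graded pieces are Higgs subbundles of canonical Higgs bundles.
\end{dfn}
This class is closed under extensions, tensor products and exterior powers. It contains every subbundle of a trivial bundle, with the zero Higgs field. The next lemma is a form of the negativity theorems of \cite{Zuo} and \cite{Bru}.

\begin{lem}\label{Lem-negativity}
Let $E$ be of Hodge type and let $\calL\subset E$ be a line subbundle killed by $\theta$. Then $\calL$ has degree $\leq 0$ on every complete curve in $T$.
\end{lem}
\begin{proof}
Let $C\to T$ be a morphism from a smooth projective curve. We show more generally that $\deg\calM\leq0$ for every line bundle $\calM$ on $C$ with a non-zero map to the kernel of $E|_C\to\Omega^1_T(\log D)|_C\otimes E|_C$. Given a filtration of $E$, such a map induces a non-zero map of the same kind to one of the graded pieces. So we may assume that $E=\gr_F\calV$ is canonical.

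Let $D_i$, $i\in I$, be the components of $D$ containing the image of $C$. Let $Z$ be the component of $\bigcap_{i\in I}D_i$ containing this image, and let $D_Z$ be the divisor cut on $Z$ by the other components of $D$. Let $W$ be the monodromy filtration of $\sum_{i\in I}\Res_{D_i}\nabla$ on $\calV|_Z$. We use the following facts on limit mixed Hodge structures (\cite{Sch}, \cite{CKS}; see also \cite[\S5]{FF}). The sheaves $\gr_F\gr^W(\calV|_Z)$ are locally free. The residues along the $D_i$ vanish on $\gr^W$. Each $\gr^W_j$ is the canonical extension of a polarizable variation on $Z\setminus D_Z$ with unipotent local monodromies.

Passing to a graded piece again, we may therefore assume that the image of $C$ is not contained in $D$. Then $E|_C$ is a canonical Higgs bundle on $C$. It is polystable of degree zero \cite{Sim}, and $\calM$ is a Higgs subsheaf. So $\deg\calM\leq0$.
\end{proof}

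\subsection{Semistable models}
A projective morphism $g:Y\to T$ is {\bf weakly semistable} over $(T,D)$ if $(Y,g^{-1}D)\to(T,D)$ is toroidal, flat and has reduced fibres. We allow $Y$ and the fibres to be disconnected. Such a morphism is log smooth and saturated, and it is smooth over $T\setminus D$. The notion is stable under base change along morphisms of snc pairs. We write $\Omega^p_Y(\log)$ and $\Omega^p_{Y/T}(\log)$ for the absolute and relative logarithmic forms.

The theorem of Abramovich--Karu \cite[Theorem 0.3]{AK} says that a projective dominant morphism of varieties with geometrically integral generic fibre becomes weakly semistable after an alteration of the base and a modification of the main component.

\begin{dfn}
Let $\calY$ be a projective $T$-scheme, not necessarily flat. By a {\bf model of level $\ell$} of $\calY$ over $(T,D)$, we mean a split $\ell$-truncated simplicial scheme $\epsilon:\calY_\bullet\to\calY$ which is a proper hypercovering over $T\setminus D$, and whose terms $g_j:\calY_j\to T$ are weakly semistable.
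\end{dfn}
We denote by $\rR\epsilon_*$ and $\rR g_*$ the total complexes formed from the terms $0\leq j\leq\ell$ and the face maps. Models pull back along morphisms of snc pairs.

\begin{lem}\label{Lem-model}
Let $\calY$ be projective over a variety $T_0$, and let $\ell\geq0$. There is an snc pair $(T,D)$ with an alteration $T\to T_0$ such that $\calY_T$ has a model of level $\ell$. We may require $D$ to contain the preimage of a given proper closed subset of $T_0$.
\end{lem}
\begin{proof}
Follow the inductive construction of hypercoverings in \cite[6.2.5]{Del}. At each step, first alter the base so that the components of the generic fibre of the coskeleton are geometrically irreducible. Then apply \cite{AK} to their reduced closures. Finally, enlarge $D$ and resolve, so that the remaining components lie over $D$. The terms constructed earlier stay weakly semistable under these base changes.
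\end{proof}

\begin{lem}\label{Lem-Hodge}
For a model $\calY_\bullet$, the sheaves $E^{p,q}=\rR^qg_*\Omega^p_{\calY_\bullet/T}(\log)$ are locally free and commute with base change. Let $\theta$ be the connecting map of
\begin{equation}\label{Equ-log}
0\to g^*\Omega^1_T(\log D)\to\Omega^1_{\calY_\bullet}(\log)\to\Omega^1_{\calY_\bullet/T}(\log)\to0.
\end{equation}
Then $(E^{1,n-1}\oplus E^{0,n},\theta)$ is of Hodge type for every $n$.
\end{lem}
\begin{proof}
For a single weakly semistable morphism $g_j$, the logarithmic Hodge sheaves are locally free and form the canonical Higgs bundles of the variations $\rR^ig_{j*}\bQ$ \cite[\S\S6--7]{IKN}. Consider the spectral sequence of the filtration by $j$. Its differential $d_1$ comes from morphisms of polarizable variations. These form a semisimple category, so the $E_2$-page again consists of canonical Higgs bundles. The higher differentials vanish over $T\setminus D$ by \cite[8.1.9]{Del}, hence vanish everywhere. The lemma follows.
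\end{proof}

\begin{lem}\label{Lem-DB}
Let $\calY_\bullet$ be a model of level $\ell$ of $\calY$, and let $\calY_D$ be the preimage of $D$ in $\calY$.
\begin{enumerate}
\item The natural map factors as $\calO_{\calY}\to\DB_{\calY,\calY_D}\otimes\calO_T(D)\to\rR\epsilon_*\calO_{\calY_\bullet}$. The first arrow does not depend on the model, and the cone of the second lies in degrees $\geq\ell$.
\item Suppose that, at a closed point $y$, the scheme $\calY$ is flat over $T$ and its fibre is Du Bois. Then the first arrow is an isomorphism near $y$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) The first arrow comes from the map of the pullback of $\calO_T(-D)$ to the ideal of $\calY_D$. We add to $\calY_\bullet$, step by step, the part of the coskeleton lying over $D$, and then extend the result to a full proper hypercovering $\calY'_\bullet$ of $\calY$. Since $\DB$ satisfies descent for proper hypercoverings \cite{HJ}, the complex $\DB_{\calY,\calY_D}$ is the total direct image of the $\DB_{\calY'_j,\calY'_{j,D}}$. The added components contribute zero. Both $\calY_j$ and its toroidal boundary $g_j^*D$ are Du Bois, so the term with $j\leq\ell$ is $\calO_{\calY_j}(-g_j^*D)$. The terms with $j>\ell$ contribute only in degrees $>\ell$.

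(2) A scheme is Du Bois near a Du Bois Cartier divisor \cite[Theorem 4.1]{KS}. So, near $y$, the scheme $\calY$ and its restrictions to all intersections of components of $D$ are Du Bois. By Mayer--Vietoris and flatness, so is $\calY_D$. Hence $\DB_{\calY,\calY_D}=\calO_{\calY}(-\calY_D)$ near $y$.
\end{proof}

\section{Obstructions and the Kodaira--Spencer map}\label{Sec-obstruction}
Throughout this section $S=\Spec A$, and $s\in S$ is a closed point with local ring $A_s$. Let $B$ be a flat $A$-algebra and $N$ an $A_s$-module. The Kodaira--Spencer map $L_{B/A}\to L_A\otimes_AB[1]$ induces
\[\ob:\Ext^1_A(L_A,N)\to\Ext^2_B(L_{B/A},B\otimes_AN).\]
The source classifies square-zero extensions $A'$ of $A_s$ by $N$. The class $\ob(A')$ vanishes if and only if $B\otimes_AA_s$ has a flat lift to $A'$ \cite[III.2]{Ill}.

\subsection{Complete local families}
\begin{dfn}
By a {\bf local family} over $(S,s)$, we mean the following data:
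\begin{enumerate}
\item a flat $S$-scheme $\calU=\Spec B$ whose fibre $U_s$ is Gorenstein and Du Bois of pure dimension $n\geq1$;
\item a regular sequence $y_1,\dots,y_n\in B$ such that $H=B/(y_1,\dots,y_n)$ is a non-zero finite free $A$-module.
\end{enumerate}
We put $\Sigma=\Spec H$. We call the family {\bf complete} if, for every finite $A_s$-module $N$, the map
\begin{equation}\label{Equ-complete}
\Ext^1_A(L_A,N)\to\Ext^2_B(L_{B/A},H\otimes_AN)
\end{equation}
induced by $\ob$ is injective.
\end{dfn}

\begin{prop}\label{Prop-isolated}
A germ of type {\rm(I)} carries a complete local family, whose fibre $U_s$ is an \'etale neighbourhood of the given singularity.
\end{prop}
\begin{proof}
By \cite{Elk-a}, the miniversal deformation is represented by a flat morphism of finite type $\calU=\Spec B\to S$ at a point $x\in U_s$. We may assume that $U_s\setminus\{x\}$ is smooth.

We first show that $\ob$ is injective. Suppose that $B\otimes_AA_s$ lifts to an extension $A'$. By versality, the resulting formal deformation is induced by a map $\hat A_s\to\hat A'$. By miniversality, its composition with $\hat A'\to\hat A_s$ is an automorphism. So $\hat A'\to\hat A_s$ has a section. The class of $A'$ then dies in $\Ext^1_A(L_A,\hat N)=\Ext^1_A(L_A,N)\otimes\hat A_s$, hence is zero.

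Next, represent $L_{B/A}$ by a complex $F_\bullet$ of finite free modules, and put $C=\mathrm{coker}(F_3\to F_2)$. Every element of every group $\Ext^2_B(L_{B/A},N')$ is an image of the tautological class in $\Ext^2_B(L_{B/A},C)$. This class vanishes on the smooth locus of $\calU\to S$. So its annihilator contains elements $y_1,\dots,y_n$ which form a system of parameters of $U_s$ at $x$, and these elements kill the functor $\Ext^2_B(L_{B/A},-)$.

After an \'etale localization of $S$ and shrinking $\calU$, the sequence $y_1,\dots,y_n$ is regular on all fibres and $H$ is finite free. Put $N_i=B/(y_1,\dots,y_i)\otimes_AN$. We have exact sequences
\[0\to N_{i-1}\xrightarrow{y_i}N_{i-1}\to N_i\to0.\]
They show that each map $\Ext^2_B(L_{B/A},N_{i-1})\to\Ext^2_B(L_{B/A},N_i)$ is injective. So (\ref{Equ-complete}) is injective.
\end{proof}

\begin{prop}\label{Prop-Hilbert}
A germ of type {\rm(II)} carries a complete local family, whose fibre $U_s$ is the affine cone over $X$.
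\end{prop}
\begin{proof}
Let $\calX\subset\bP^r_S$ be the universal family over a small affine neighbourhood of $s=[X]$. The cone over $X$ has depth $\geq2$, so $\rH^0(\bP^r,\calO(j))\to\rH^0(X,\calO(j))$ is surjective for all $j\geq0$. By cohomology and base change, after shrinking $S$, the ring $B=\bigoplus_{j\geq0}\rH^0(\calX,\calO(j))$ is an $A$-flat quotient of $A[x_0,\dots,x_r]$. Its fibre at $s$ is the homogeneous coordinate ring of $X$.

The class $\ob(A')$ is homogeneous of degree $0$, and it is the obstruction to a graded flat lift \cite[IV.2]{Ill}. Such a lift is a quotient of $A'[x_0,\dots,x_r]$. It defines a map $\Spec A'\to\Hilb$, which splits $A'\to A_s$. So $\ob$ is injective.

Represent $L_{B/A}$ by a complex $F_\bullet$ of finite graded free modules. Choose homogeneous $y_i$ lifting a system of parameters of the fibre, whose degrees exceed those of all generators of $F_1$, $F_2$ and $F_3$. After shrinking $S$, these data form a local family. The map $B\otimes N\to H\otimes N$ induces an isomorphism on the degree $0$ part of $\Ext^2_B(L_{B/A},-)$. So the family is complete.
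\end{proof}

\subsection{A splitting of the dual Kodaira--Spencer map}\label{SSec-split}
Fix a local family. The ring $H\otimes_Ak(s)$ is Artinian and Gorenstein. So, after shrinking $S$, there is a surjection $\lambda:H\to A$ which freely generates the $H$-module $\Hom_A(H,A)$.

Put $J=L_B\otimes^{\rL}_BH$, viewed as a complex of $A$-modules. Choose a finite free $A$-module $G$ with a map $G\to J$ which is surjective on $\rH^0$. Define
\begin{equation}\label{Equ-K}
\begin{split}
K&=\fib(L_A\otimes_AH\to J)=L_{B/A}\otimes^{\rL}_BH[-1],\\
K'&=\fib\big((L_A\otimes_AH)\oplus G\to J\big).
\end{split}
\end{equation}
Then $K'$ lies in degrees $\leq0$, and the projection $\partial:K'\to L_A\otimes_AH$ is surjective on $\rH^0$.

\begin{prop}\label{Prop-split}
If the family is complete, then after shrinking $S$ there is an $A$-linear map
\[\sigma:\Omega_A\to\rH^0(K')\qquad\text{with}\qquad\lambda\partial\sigma=\mathrm{id}_{\Omega_A}.\]
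\end{prop}
\begin{proof}
All cohomology modules involved are finite, so we may replace $A$ by $A_s$. For a finite module $N$, adjunction and the choice of $\lambda$ give
\[\Ext^1_A(K,N)=\Ext^2_B(L_{B/A},\Hom_A(H,N))=\Ext^2_B(L_{B/A},H\otimes_AN).\]
Under this identification, the map on $\Ext^1_A(-,N)$ induced by $K\to K'\xrightarrow{\lambda\partial}L_A$ is (\ref{Equ-complete}), up to sign. Hence $\Ext^1_A(L_A,N)\to\Ext^1_A(K',N)$ is injective.

Let $C$ be the cone of $\lambda\partial$. It lies in degrees $\leq-1$. Take $N=\rH^{-1}(C)$. The composition $e:L_A\to C\to N[1]$ vanishes on $K'$, so $e=0$. Thus $\fib(e)\to L_A$ has a section. By the octahedral axiom, $\lambda\partial$ factors through a map $K'\to\fib(e)$ with cone $\tau^{\leq-2}C$. This map is an isomorphism on $\rH^0$, and we obtain $\sigma$.
\end{proof}
We call a local family {\bf split} if such data $\lambda$, $G$, $\sigma$ exist. This property is preserved by \'etale base change on $S$.

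\section{Local cohomology and Hodge bundles}
Fix a local family. Embed $\calU$ as a closed subscheme of $\bA^r_S$, and let $f:\calX\to S$ be its closure in $\bP^r_S$. The morphism $f$ need not be flat at infinity. Since $\Sigma$ is finite over $S$, it is closed in $\calX$.

The Koszul complex of $y_1,\dots,y_n$ gives a map $\calO_\Sigma\to\calO_{\calU}[n]$. As $\calO(1)$ is trivialized on $\calU$, we get a map $\calO_\Sigma\to\calO_{\calX}(-k)[n]$ for every $k$. For a form $h$ of degree $2k$ on $\bP^r_{\bC}$, let $\calX^h\to\calX$ be the double cover defined by $h$. Its structure sheaf is $\calO_{\calX}\oplus\calO_{\calX}(-k)$. So every finite disjoint union $\gamma:\calY\to\calX$ of such covers comes with a map
\[\eta:\calO_\Sigma\to\gamma_*\calO_{\calY}[n].\]
Given a morphism $T\to S$ and a model of $\calY_T$, it induces $\eta_T:H_T=H\otimes_A\calO_T\to E^{0,n}$.

\begin{lem}\label{Lem-Serre}
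Let $u\in S$ be a closed point. Let $\calR$ be a bounded complex with coherent cohomology on $\bP^r_{\bC}$. Suppose that we are given, near $\Sigma_u$, a map $\calO_{U_u}\to\calR$ whose cone lies in degrees $\geq n$. Then the induced map $H_u\to\rH^n(\bP^r,\calR(-k))$ is injective for $k\gg0$.
\end{lem}
\begin{proof}
The map $H_u\to\rH^n_{\Sigma_u}(\calO_{U_u})$ is injective, because $y_1,\dots,y_n$ is a regular sequence on $U_u$ along $\Sigma_u$. The map from there to $\rH^n_{\Sigma_u}(\calR)$ is injective by hypothesis. Let $\calR^\vee$ be the Grothendieck dual of $\calR$. By local duality, we obtain a surjection from $\calH^{-n}(\calR^\vee)$ onto the sheaf of finite length $H_u^*$. For $k\gg0$, the dual of the map in the lemma is
\[\rH^0(\bP^r,\calH^{-n}(\calR^\vee)(k))\to H_u^*.\]
This is surjective by Serre vanishing.
\end{proof}

\begin{prop}\label{Prop-subbundle}
Let $(S',s')\to(S,s)$ be a morphism from a pointed variety. After shrinking $S$ and $S'$, there are a union of double covers $\gamma:\calY\to\calX$, an snc pair $(T,D)$ with an alteration $T\to S'$, and a model of $\calY_T$, with the following properties.
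\begin{enumerate}
\item The map $\eta_T:H_T\to E^{0,n}$ is injective on the fibre at every point of $T$ over $s'$.
\item Assume that $U_s$ has rational singularities. Let $u\in S$ be a closed point, and let $Z\to\calY_u$ be a morphism from a smooth projective scheme whose image contains $\gamma^{-1}(U_u)$. Then $H_u\to\rH^n(Z,\calO_Z)$ is injective.
\end{enumerate}
\end{prop}
\begin{proof}
Both properties persist if we add further double covers to $\calY$, so we treat them separately. All models below have level $\ell=n+\dim S'+2$.

(1) Choose a model $\epsilon:\calX_\bullet\to\calX_{T_1}$ over an snc pair $(T_1,D_1)$, with $T_1$ an alteration of $S'$. Let $t\in T_1$ be a closed point over $s'$. By Lemma \ref{Lem-DB}, the cone of $\calO_{\calX_{T_1}}\to\rR\epsilon_*\calO_{\calX_\bullet}$ lies in degrees $\geq\ell$ near the fibre $U_s$ over $t$. Take the derived restriction to $t$. We get a map from $\calO_{U_s}$ to $\calR=\rR\epsilon_*\calO_{\calX_{\bullet,t}}$ whose cone lies in degrees $\geq\ell-\dim S'$. By Lemma \ref{Lem-Serre}, there is $k>0$ such that
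\[H_s\to\rH^n(\calX_{\bullet,t},\calO(-k))\]
is injective.

Let $h$ be a general form of degree $2k$. By Bertini's theorem, its zero locus is transversal to all toroidal strata of all the fibres $\calX_{j,t}$. So $\calX_\bullet\times_{\calX}\calX^h$ is a model of $\calX^h$ over a neighbourhood $V_t$ of $t$. For this model, $\eta$ is injective on the fibre at $t$. By Lemma \ref{Lem-Hodge}, it is injective on all fibres over $V_t$ once we shrink $V_t$.

Finitely many $V_t$ cover the fibre of $T_1$ over $s'$. Let $\calY$ be the union of the corresponding double covers. Choose a model of $\calY$ over a further alteration $(T,D)\to(T_1,D_1)$. Over the preimage of $V_t$, we now have two models of $\calX^h$. By Lemma \ref{Lem-DB}(1), they have the same $E^{0,n}$, compatibly with $\eta$. This proves (1).

(2) By \cite{Elk-b}, after shrinking $S$, every $U_u$ has rational singularities along $\Sigma_u$. Let $V$ be a projective resolution of the union of the components of $\calX_u$ that meet $\Sigma_u$. Apply Lemma \ref{Lem-Serre} to the derived direct image of $\calO_V$. We find that, for $k\gg0$ and general $h$, the double cover $V^h$ is smooth and $H_u\to\rH^n(V^h,\calO)$ is injective. Resolutions exist in families over the strata of a stratification of $S$, and both conditions on $h$ are open on each stratum. So finitely many forms $h$ suffice for all $u$. We include their double covers in $\calY$.

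Now let $Z\to\calY_u$ be as in the statement, and take a form $h$ that works for $u$. Each component of $V^h$ is birational to a component of $\calY_u$ meeting $\gamma^{-1}(U_u)$. So it is rationally dominated by a component of $Z$. A dominant rational map of smooth projective varieties induces an injection on $\rH^n(\calO)$. This proves (2).
\end{proof}

\section{Singularities of deformation spaces}\label{Sec-proof}

\subsection{A general criterion}
\begin{thm}\label{Thm-criterion}
Suppose that $(S,s)$ carries a split local family. Let $i:(S',s')\to(S,s)$ be a morphism from a pointed variety. Let $q:S'\to M$ be a finite surjection onto a normal variety of dimension $m$, with $q^{-1}(o)=\{s'\}$. Let $\calF$ be a coherent sheaf of rank $m$ on $S'$ with a map $\calF\to i^*\Omega_S$. Assume that the image of $\calF$ in $\Omega_{S'}$ contains that of $q^*\Omega_M$ outside a subset of codimension $\geq2$.

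Then a neighbourhood of $o$ in $M$ is generalized log canonical. It is generalized klt if $U_s$ has rational singularities.
\end{thm}
\begin{proof}
Take $\calY$, $(T,D)$ and a model $g:\calY_\bullet\to T$ as in Proposition \ref{Prop-subbundle}. Write $\nu:T\to S$, $\pi:T\to M$ and $a:\calY_\bullet\to\calX$ for the natural maps. Since $\pi$ is proper, we may shrink $M$ so that $\eta_T$ identifies $H_T$ with a subbundle of $E^{0,n}$. This remains true when we replace $(T,D)$ by an snc modification.

\medskip\noindent{\bf Step 1: a Higgs bundle.}
For a complex $\calM$ on $\calX$, tensoring with $\eta$ and adjunction give a natural map
\[\rL\nu^*\rR f_*(\calM\otimes^{\rL}\calO_\Sigma)\to\rR g_*\rL a^*\calM[n].\]
Apply this to $\rL f^*L_S\to L_{\calX}$, and compose with the pullback of forms to (\ref{Equ-log}). We get a commutative square
\begin{equation}\label{Equ-square}
\begin{array}{ccc}
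\rL\nu^*(L_A\otimes H)&\longrightarrow&\rL\nu^*J\\
\big\downarrow&&\big\downarrow\\
\Omega^1_T(\log D)\otimes\rR g_*\calO[n]&\longrightarrow&\rR g_*\Omega^1_{\calY_\bullet}(\log)[n].
\end{array}
\end{equation}
Its left arrow induces $d\nu\otimes\eta_T$ on $\calH^0$. Put $G_T=G\otimes_A\calO_T$ and define
\[P=\fib\Big(\big(\Omega^1_T(\log D)\otimes\rR g_*\calO[n]\big)\oplus G_T\to\rR g_*\Omega^1_{\calY_\bullet}(\log)[n]\Big),\qquad\calW=\calH^0(P).\]
The first projection gives $\theta:\calW\to\Omega^1_T(\log D)\otimes E^{0,n}$. The square (\ref{Equ-square}) gives a map $\rL\nu^*K'\to P$ compatible with the projections. On $\calH^0$, this is a map
\begin{equation}\label{Equ-alpha}
\alpha:\nu^*\rH^0(K')\to\calW\qquad\text{with}\qquad\theta\alpha=(d\nu\otimes\eta_T)\partial.
\end{equation}
By (\ref{Equ-log}), the fibre of $P\to G_T$ is $\rR g_*\Omega^1_{\calY_\bullet/T}(\log)[n-1]$. So we have an exact sequence
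\[0\to E^{1,n-1}\to\calW\to\calG\to0,\qquad\calG=\ker(G_T\to E^{1,n}).\]
On $E^{1,n-1}$, the map $\theta$ is the Higgs field of Lemma \ref{Lem-Hodge}, up to sign.

The subsheaf $\calG$ is saturated in $G_T$. After a modification of $T$ resolving the associated map to a Grassmannian, it is a subbundle. Then $\calW$ is locally free, and its formation commutes with further modifications. Extend $\theta$ by zero to $E=\calW\oplus E^{0,n}$. This Higgs bundle is an extension of $(\calG,0)$ by $E^{1,n-1}\oplus E^{0,n}$. Hence it is of Hodge type.

\medskip\noindent{\bf Step 2: a Higgs subbundle.}
Let $\calF_T\subset\calW$ be the saturation of the image of the pullback of $\calF$ under $\alpha\sigma$. After one more modification, $\calF_T$ is a subbundle. By (\ref{Equ-alpha}), we have
\[\theta(\calF_T)\subset\Omega^1_T(\log D)\otimes H_T\]
at the generic point. This holds everywhere, because $H_T$ is a subbundle of $E^{0,n}$. So we may define
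\[\psi=\lambda\theta:\calF_T\to\Omega^1_T(\log D).\]
Since $\lambda\partial\sigma=\mathrm{id}$, the composition of $\psi$ with the map from the pullback of $\calF$ is $d\nu$. By the hypothesis on $\calF$, it follows that $\calF_T$ has rank $m$ and that $\psi$ is injective. It also follows that the image of $\psi$ contains that of $\pi^*\Omega_M$ over the complement of a subset of codimension $\geq2$ in $M$. Thus $\det\psi$ embeds $\calL=\det\calF_T$ into $\omega_T(D)$, and condition (2) of Lemma \ref{Lem-descent} holds.

Now $\calF_T\oplus H_T$ is a Higgs subbundle of $E$ whose Higgs field has trace zero. Its determinant is therefore a line subbundle of an exterior power of $E$, killed by $\theta$. As $H_T$ is a trivial bundle, this determinant is isomorphic to $\calL$. By Lemma \ref{Lem-negativity}, condition (1) of Lemma \ref{Lem-descent} holds as well. So $M$ is generalized log canonical.

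\medskip\noindent{\bf Step 3: the rational case.}
Assume that $U_s$ has rational singularities. By Lemma \ref{Lem-descent}, it suffices to show that $\psi$ has no residue along any component $D_0$ of $D$. Let $Z$ be a projective resolution of the reduced divisor $g_0^{-1}(D_0)\subset\calY_0$. Projection to the term $j=0$, followed by the residue along the components of this divisor, gives
\[\rho:\rR^ng_*\Omega^1_{\calY_\bullet}(\log)\to\rR^ng_{0*}\calO_Z.\]
Pullbacks of K\"ahler forms have no residue, so $\rho$ kills the image of $G_T$. On $\Omega^1_T(\log D)\otimes E^{0,n}$, the map $\rho$ is $\Res_{D_0}$ followed by restriction to $Z$.

Let $w$ be a local section of $\calF_T$. By the definition of $P$, the image of $\theta w$ in $\rR^ng_*\Omega^1_{\calY_\bullet}(\log)$ lies in the image of $G_T$. Hence $\Res_{D_0}(\theta w)\in H_T|_{D_0}$ maps to zero in $\rR^ng_{0*}\calO_Z$.

The scheme $\gamma^{-1}(\calU)_T$ is flat over $T$, so it lies in the image of $\calY_0$. For general $t\in D_0$, Proposition \ref{Prop-subbundle}(2) therefore applies to $Z_t$. We conclude that $\Res_{D_0}(\theta w)=0$, as required.
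\end{proof}

\subsection{Isolated singularities and Hilbert schemes}
\begin{proof}[Proof of Theorem \ref{Intro-main} in cases {\rm(I)} and {\rm(II)}]
By Propositions \ref{Prop-isolated}, \ref{Prop-Hilbert} and \ref{Prop-split}, every sufficiently small affine representative of $(S,s)$ carries a split local family.

Under condition (a), choose representatives such that $q:S'\to M$ is finite and $q^{-1}(o)=\{s'\}$. Replace $S'$ by a reduced irreducible component dominating $M$. Take $\calF=q^*\Omega_M$, which maps to $i^*\Omega_S$ by the differential of $S\to M$.

Under condition (b), take $S'=M$ and $\calF=i^*\Omega_S$. This sheaf has rank $\dim M$, since $S$ is generically reduced along $S_1$. It surjects onto $\Omega_M$ in codimension one, since $S_1$ is smooth in codimension one.

In both cases, Theorem \ref{Thm-criterion} applies.
\end{proof}

\subsection{Calabi--Yau varieties}
\begin{proof}[Proof of Theorem \ref{Intro-main} in case {\rm(III)}]
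Embed $X\subset\bP^r$ by a sufficiently ample complete linear system. Then its homogeneous coordinate ring is $R=\bigoplus_{j\geq0}\rH^0(X,\calO(j))$, and $\rH^i(X,\calO(j))=0$ for $i,j>0$. By Serre duality and our hypotheses, $R$ is Cohen--Macaulay with $\omega_R\cong R$. The blow-up of the vertex is a line bundle over $X$, hence is Du Bois. Therefore
\[\DB_{\Spec R,0}=\bigoplus_{j>0}\rR\Gamma(X,\calO(j))=R_{>0},\]
and $R$ is Du Bois. Thus $(\Hilb,[X])$ is of type (II).

The Euler sequence gives $\rH^1(X,T_{\bP^r}|_X)=0$, as $\rH^1(X,\calO(1))=\rH^2(X,\calO_X)=0$. So the Hilbert scheme is formally smooth over the deformation functor of $X$. The Kuranishi space $\Def(X)$ is represented by a transversal slice, and $(\Hilb,[X])\cong\Def(X)\times\bA^c$ for some $c$. In particular, $\Def(X)$ is a retract of $\Hilb$. Given $M$ as in the theorem, we choose $S'$ and $\calF$ for $\Def(X)$ as in the previous proof. We map $S'$ to $\Hilb$ by the inclusion, and $\calF$ to the pullback of $\Omega_{\Hilb}$ by the retraction. Theorem \ref{Thm-criterion} shows that $M$ is generalized log canonical.

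Now suppose that $X$ has rational singularities. The cone does not, so we run the argument on the universal family $f:\calX\to S=\Spec A\subset\Hilb$ itself. As $\rH^1(X,\calO_X)=0$, we may assume that $\omega_{\calX/S}\cong\calO_{\calX}$. In Subsection \ref{SSec-split}, replace $H$ and $J$ by
\[\rR\Gamma(\calX,\calO)[d]\qquad\text{and}\qquad\rR\Gamma(\calX,L_{\calX})[d],\]
and let $\lambda$ be the trace map. Both complexes lie in degrees $\leq0$. By Grothendieck duality,
\[\Ext^1_A(K,N)=\Ext^2_{\calX}(L_{\calX/S},f^*N),\]
and $\lambda\partial$ induces the obstruction to lifting $\calX$. This obstruction map is injective. Indeed, any lift of $\calX$ embeds into $\bP^r$, by the vanishing of $\rH^1(X,T_{\bP^r}|_X)$, and so splits the extension. The proof of Proposition \ref{Prop-split} therefore gives $\sigma$.

Next put $n=d$, $\calY=\calU=\calX$ and $H_T=\nu^*\rR^df_*\calO_{\calX}\cong\calO_T$. Replace $\calO_\Sigma$ by $\calO_{\calX}[d]$, and $\eta$ by the identity. For any model of level $>d$, Lemma \ref{Lem-DB} shows that $H_T\to E^{0,d}$ is an isomorphism near the fibre over $s'$. Moreover, the nearby fibres $\calX_u$ have rational singularities. So $\rH^d(\calX_u,\calO)$ injects into $\rH^d(Z,\calO)$ for every smooth projective $Z$ surjecting onto $\calX_u$. These are the two conclusions of Proposition \ref{Prop-subbundle}. Steps 1--3 of the proof of Theorem \ref{Thm-criterion} use only these conclusions and $\sigma$. They show that $M$ is generalized klt.
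\end{proof}

\subsection{The failure of Murphy's law}\label{SSec-Murphy}
\begin{proof}[Proof of Corollary \ref{Intro-Murphy}]
Let $M=\{x^4+y^4+z^4=0\}$. It is normal and Gorenstein. The blow-up of the origin has discrepancy $-2$, so $M$ is not log canonical.

A germ with the singularity type of $M$ becomes isomorphic to $M\times\bA^b$ after multiplying it by some $\bA^c$. So if a germ $S$ of type (I), (II) or (III) had such a retract, then $M$ would be a retract of $S\times\bA^c$. In case (III), we may replace $S$ by the Hilbert scheme. Thus we may assume that $S$ carries a split local family. Its pullback to $S\times\bA^c$ is again split: the additional summand of the module of differentials is free, so it lifts along the surjection $\lambda\partial$. Apply Theorem \ref{Thm-criterion} with $S'=M$ and $\calF=\Omega_M$. Together with Lemma \ref{Lem-glc}, it shows that $M$ is log canonical, a contradiction.
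\end{proof}

\end{document}
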